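\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Liouville theorems of every order]{Liouville theorems of every order and isolated singularities in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of the Lane--Emden equation of order $2\gamma$ in $\Hn$, written in integral form, for all $n\ge1$, all $0<2\gamma<Q$ and all exponents up to the critical one. No condition at infinity is imposed. There are no solutions in the subcritical range, and at the critical exponent the only ones are the Frank--Lieb bubbles. We also prove that critical solutions with a point singularity are cylindrically symmetric, we obtain a Caffarelli--Gidas--Spruck theorem for isolated singularities of the CR Yamabe equation, and we classify the critical points of the CR Beckner--Onofri functional. The proofs rest on a nonlinear plurisubharmonic extension of the solution to the complex ball.
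\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{main}
u(\xi)=\int_{\Hn}\frac{u(\xi')^p}{d(\xi,\xi')^{Q-2\gamma}}\,d\xi'\quad\text{in }\Hn,
\end{equation}
where $\Hn$ is the Heisenberg group, $d$ is the Kor\'anyi distance (see Section \ref{prel}), $Q=2n+2$, and
$$
0<\gamma<\frac Q2,\qquad 1<p\le p^*:=\frac{Q+2\gamma}{Q-2\gamma}.
$$
By a \emph{solution} we mean a measurable function $u:\Hn\to(0,\infty]$, not identically infinite, which satisfies \eqref{main} at every point.

Up to a positive constant, the kernel in \eqref{main} is the fundamental solution of the CR covariant operator $\mathcal L_\gamma$ of order $2\gamma$ (a result of Cowling, see \cite[Section 4.1]{FL}). For $\gamma=m\in\{1,\dots,n\}$ this is the CR GJMS operator
$$
\mathcal L_m=\prod_{j=1}^m\Big(-\tfrac12\Delta_{\Hn}+i(m+1-2j)\partial_t\Big).
$$
In particular, the case $\gamma=1$, $p=p^*$ corresponds to the CR Yamabe equation
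\begin{equation}\label{yam}
-\Delta_{\Hn}u=2n^2u^{\frac{Q+2}{Q-2}}.
\end{equation}
For general $\gamma$ and $p=p^*$, \eqref{main} is the Euler--Lagrange equation of the Hardy--Littlewood--Sobolev inequality in $\Hn$. Frank and Lieb \cite{FL} proved that the solutions which come from its maximizers are
\begin{equation}\label{bub}
\mathcal U_{\lambda,\mu}(z,t)=\frac{C}{\big|t+i|z|^2+z\cdot\mu+\lambda\big|^{\frac{Q-2\gamma}{2}}},\qquad \lambda\in\C,\quad\mu\in\C^n,\quad\operatorname{Im}\lambda>\frac{|\mu|^2}{4},
\end{equation}
with $C=C(n,\gamma,\lambda,\mu)>0$. We call these functions \emph{bubbles}. Their proof uses the sign of the second variation, so it does not apply to other solutions.

Entire solutions of the second order equation are now understood. Jerison and Lee \cite{JL} classified the finite energy solutions of \eqref{yam} by means of a divergence identity. Catino, Li, Monticelli and Roncoroni \cite{CLMR}, whose paper is our starting point, removed the energy assumption for $n=1$ and replaced it by a decay condition for $n\ge2$; see also Flynn and V\'etois \cite{FV}. The unconditional result for $n\ge2$ is due to J.~Li \cite{JLi} and, independently, to Li, Liu and Ma \cite{LLM}; another approach is proposed in \cite{Liu}. The subcritical case with $\gamma=1$ was settled by Ma and Ou \cite{MO}, again through the identity of Jerison and Lee. A partial Liouville theorem for $\gamma=\frac12$ is in \cite{CT}. Solutions of \eqref{yam} which are singular at the origin were constructed by Afeltra \cite{Af1,Af2}.

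In $\mathbb R^n$ the corresponding theory goes back to Gidas and Spruck \cite{GS} and to Caffarelli, Gidas and Spruck \cite{CGS}, who also proved the symmetry and the asymptotic symmetry of singular solutions. Higher orders were treated in \cite{ChY,Lin,WX}. For the integral equation, the classification problem posed by Lieb \cite{Lieb} was solved by Chen, Li and Ou \cite{CLO} and by Y.~Y.~Li \cite{YLi}, using moving planes and moving spheres. The kernel comparison behind these methods fails in $\Hn$. For instance, the reflection $\xi=(z,t)\mapsto\xi^*=(\bar z,-t)$ does not fix $\{t=0\}$ pointwise, so the inequality $d(\xi,\xi')\le d(\xi^*,\xi')$ does not hold throughout $\{t>0\}$. Moving planes do work under an a priori symmetry assumption, see \cite{BP,GV}.

Our first result covers all orders, dimensions and exponents.

\begin{theorem}\label{teo1}
Let $n\ge1$, $0<\gamma<Q/2$, $1<p\le p^*$, and let $u\in L^{\frac{2Q}{Q-2\gamma}}_{\loc}(\Hn)$ be a solution of \eqref{main}. Then $p=p^*$ and $u$ is one of the bubbles \eqref{bub}.
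\end{theorem}

\begin{corollary}\label{cor}
Let $1\le m\le n$ and $1<p\le\frac{Q+2m}{Q-2m}$. If $u$ is a positive smooth solution of $\mathcal L_mu=u^p$ in $\Hn$, then $p=\frac{Q+2m}{Q-2m}$ and $u$ is a constant multiple of a bubble.
\end{corollary}

The same method gives the symmetry of singular solutions.

\begin{theorem}\label{teo2}
Let $p=p^*$. Let $u$ be a solution of \eqref{main} which is locally bounded outside a closed set $\Lambda\subset\Hn$ and is not a bubble. Then
$$
u(\xi)\le C(n,\gamma)\,d(\xi,\Lambda)^{-\frac{Q-2\gamma}{2}}.
$$
If $\Lambda\subset\{z_1=0\}$, then $u$ is invariant under the rotations $z_1\mapsto e^{i\vartheta}z_1$. If $\Lambda\subset\{z=0\}$, then $u$ depends only on $|z|$ and $t$.
\end{theorem}

By Lemma \ref{repr}, this applies to positive smooth solutions of the critical equation $\mathcal L_mu=u^{p^*}$ in $\Hn\setminus\{0\}$. For \eqref{yam} we also have a local statement.

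\begin{theorem}\label{teo3}
Let $n\ge1$ and let $u$ be a positive smooth solution of \eqref{yam} in $B_2\setminus\{0\}$. Then either $u$ extends smoothly to $B_2$, or there is $C>0$ such that
$$
C^{-1}|\xi|^{-n}\le u(\xi)\le C|\xi|^{-n}\quad\text{in }B_1\setminus\{0\}.
$$
In both cases $u(Az,t)=(1+o(1))\,u(z,t)$ as $(z,t)\to0$, uniformly in $A\in U(n)$.
\end{theorem}

Finally we treat the endpoint $2\gamma=Q$. Let $\sigma$ be the invariant probability measure on the unit sphere $\Sp\subset\C^{n+1}$. The Euler--Lagrange equation of the Beckner--Onofri inequality of Branson, Fontana and Morpurgo \cite{BFM} can be written as
\begin{equation}\label{liou}
F(\zeta)=Q\int_\Sp\log\frac1{|1-\zeta\cdot\bar\eta|}\,e^{F(\eta)}d\sigma(\eta)+c,\qquad\int_\Sp e^Fd\sigma=1,
\end{equation}
with $c\in\mathbb R$. See \cite{CaY} for its relation to $Q'$-curvature. The minimizers were found in \cite{BFM}, and we show that there are no other critical points.

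\begin{theorem}\label{teo4}
Every continuous solution of \eqref{liou} has the form
$$
e^{F(\zeta)}=(1-|y|^2)^{n+1}|1-\zeta\cdot\bar y|^{-Q}\quad\text{for some }y\in\C^{n+1},\ |y|<1.
$$
\end{theorem}

For $\gamma=1$, Theorem \ref{teo1} gives a new proof of the results recalled above. Its critical case is also stated, for $C^2$ solutions, in a preprint of Prajapat and Varghese \cite{PV} based on moving planes. We have not verified that argument and we use nothing from it. To our knowledge, the full subcritical range for $\gamma\ne1$ and Theorems \ref{teo2}--\ref{teo4} are new, and Theorem \ref{teo2} is new already for \eqref{yam}.

The idea of the proofs is the following. We regard $\Hn$ as the boundary of the unit ball of $\C^{n+1}$, and functions on the ball as homogeneous functions on a cone in $\C^{1,n+1}$. We extend the integral operator in \eqref{main} to a positive operator on the closed ball. The complex Hessian intertwines it with a second positive operator $G$, which is the same fractional integral on a sphere of two more complex dimensions (Proposition \ref{inter}). Since powers preserve logarithmic plurisubharmonicity, a monotone iteration gives an extension of $u$ with nonnegative complex Hessian. A diagonal entry of this Hessian is a subsolution of a linear integral equation, and its Lorentzian trace is a supersolution of the same equation. Comparing the two, we find that either the entry vanishes, which is a symmetry of $u$, or $u$ is a bubble.

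The use of homogeneous functions is classical, see e.g.\ \cite{Gr}, and the first step of our iteration is the Poisson transform, on which the linear extension of \cite{FGMT} is based. We also use the doubling lemma of \cite{PQS} and the fact that bubbles are isolated among all solutions. The latter was proved for \eqref{yam} by J.~Li \cite{JLi}, and our Lemma \ref{iso} adapts his barycentre argument. The lower bound in Theorem \ref{teo3} follows the Pohozaev argument known in $\mathbb R^n$, see \cite{KMPS}. We do not decide whether the singular solutions in $\Hn\setminus\{0\}$ are periodic under dilations.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{prel} fixes the notation and constructs the extension. Sections \ref{s1}--\ref{s4} contain the proofs of the four theorems. The isolation of bubbles is proved in Appendix \ref{appA}, and two standard facts about \eqref{main} in Appendix \ref{appB}.

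\section{Preliminaries and Notations}\label{prel}

On $\Hn=\C^n\times\mathbb R$ we use the product $(z,t)\circ(z',t')=(z+z',t+t'+2\operatorname{Im}z\cdot\bar z')$, the dilations $\delta_r(z,t)=(rz,r^2t)$ and the gauge $|(z,t)|=(|z|^4+t^2)^{1/4}$. We set $d(\xi,\xi')=|\xi'^{-1}\circ\xi|$, and $B_R(\xi)$, $B_R=B_R(0)$ are the metric balls. The sub-Laplacian is $\Delta_{\Hn}=\sum_j(Z_j\bar Z_j+\bar Z_jZ_j)$, where $Z_j=\partial_{z_j}+i\bar z_j\partial_t$. We put
$$
N=n+1,\qquad\alpha=\frac{Q-2\gamma}4,\qquad\beta=\frac{Q+2\gamma}4,
$$
so that $\alpha+\beta=N$, $\beta-\alpha=\gamma$ and $p^*=\beta/\alpha$.

\subsection*{Homogeneous functions}
Let $\B\subset\C^N$ be the unit ball and $\Sp=\partial\B$. Let $\C^{1,N}$ be $\C^{N+1}$, with standard basis $E_0,\dots,E_N$ and with the form
$$
\ip XY=X_0\bar Y_0-\sum_{j=1}^NX_j\bar Y_j.
$$
A function $h$ on the cone $\{X\ne0:\ip XX\ge0\}$, or on its interior or boundary, has \emph{weight} $\tau$ if $h(cX)=|c|^{-2\tau}h(X)$ for $c\in\C\setminus\{0\}$. We identify it with the function $h(x)=h(1,x)$ on $\overline\B$, $\B$ or $\Sp$. The basic examples are
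$$
\rho=\ip XX=1-|x|^2,\qquad U_o=|\ip Xo|^{-2}\quad(o\in\C^{1,N}\setminus\{0\}),
$$
of weights $-1$ and $1$. Note that $U_{E_0}=1$ on $\overline\B$. The group $U(1,N)$ acts on functions of each weight by composition, and it acts transitively on $\B$. The integral $\int_\Sp h\,d\sigma$ is invariant when $h$ has weight $N$.

For $v\in\C^{1,N}$ we consider the constant coefficient operators
$$
\partial_v=\sum_{j=0}^Nv_j\frac{\partial}{\partial X_j},\qquad D_v=\partial_v\overline{\partial_v},\qquad\Box=D_{E_0}-\sum_{j=1}^ND_{E_j}.
$$
Both $D_v$ and $\Box$ raise the weight by one, $\Box$ commutes with $U(1,N)$, and
\begin{equation}\label{DU}
D_vU_o^\tau=\tau^2|\ip vo|^2U_o^{\tau+1},\qquad\Box U_o^\tau=\tau^2\ip ooU_o^{\tau+1}.
\end{equation}
If $h$ has weight $\tau$, then $\Box h=\tau^2h-\sum_{j\ge1}h_{j\bar j}$ at $x=0$. By invariance,
\begin{equation}\label{cas}
\rho\,\Box h=-\rho^{-\tau}\Delta_\B(\rho^\tau h)-\tau(N-\tau)h,
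\end{equation}
where $\Delta_\B$ is the invariant Laplacian of $\B$ which equals $\sum_j\partial_j\bar\partial_j$ at the origin. So $\Box$ is elliptic in $\B$. Also, $\Box h=0$ is an eigenvalue equation for $\Delta_\B$, so its radial solutions in $\B$ form a line. By \eqref{DU} this line is spanned by
\begin{equation}\label{rad}
x\mapsto\int_\Sp|1-x\cdot\bar\eta|^{-2\tau}d\sigma(\eta).
\end{equation}
This function is continuous on $\overline\B$ for $\tau=\alpha$ and unbounded for $\tau=\beta$, because $2\alpha<N<2\beta$.

\subsection*{Two integral operators}
For $f\in L^1(\Sp)$ and $x\in\overline\B$ let
$$
Kf(x)=c\int_\Sp|1-x\cdot\bar\eta|^{-2\alpha}f(\eta)\,d\sigma(\eta),
$$
with $c$ such that $K1=1$ on $\Sp$. Since $\alpha+\beta=N$, the operator $K$ maps weight $\beta$ to weight $\alpha$ and commutes with $U(1,N)$. By \eqref{DU}, $\Box Kf=0$ in $\B$.

Next let $\Sp'$ be the unit sphere of $\C^N\times\C^2$, with probability measure $\sigma'$. We identify functions on $\B$ with $U(2)$-invariant functions on $\Sp'$ through the projection onto $\C^N$. This projection sends $\sigma'$ to a multiple of $\rho\,dx$. Define
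$$
Gh(\zeta)=c'\int_{\Sp'}|1-\zeta\cdot\bar\eta|^{-2\alpha-2}h(\eta)\,d\sigma'(\eta),
$$
with $c'$ such that $G1=\alpha^2/\beta^2$. We view $G$ as an operator on functions on $\B$. Since $(\alpha+1)+(\beta+1)=N+2$ and $U(1,N)\subset U(1,N+2)$, it maps weight $\beta+1$ to weight $\alpha+1$ and commutes with $U(1,N)$. We will use the following properties.
\begin{itemize}
\item[(G1)] $G$ is symmetric with respect to $\rho\,dx$ and bounded on $L^1(\rho\,dx)$, and $Gh\ge c\int_\B h\rho\,dx$ for $h\ge0$.
\item[(G2)] Some power of $G$ maps $L^1(\rho\,dx)$ boundedly into $L^\infty$.
\item[(G3)] If $h\in L^1(\rho\,dx)\cap C^s_{\loc}(\B)$, then $Gh\in C^{s+\eps}_{\loc}(\B)$, whenever $0<\eps<\min\{\gamma,1\}$ and $s,s+\eps$ are positive non-integers.
\end{itemize}
Indeed, the set $\{\eta:|1-\zeta\cdot\bar\eta|<r\}$ has measure comparable to $r^{N+2}$. So the kernel lies in some $L^q$, $q>1$, in each variable, and it is bounded below. This gives (G1) and, by Young's inequality, (G2). For (G3), cut the kernel smoothly into pieces where $|1-\zeta\cdot\bar\eta|\approx2^{-j}$. The $j$-th piece commutes with $U(N+2)$ and has norm $O(2^{-j(\gamma-k)})$ from $C^s(\Sp')$ to $C^{s+k}(\Sp')$ for $k=0,1$. Interpolate and sum, and then localize using the smoothness of the kernel off the diagonal.

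\subsection*{The equation on the sphere}
For $\xi=(z,t)\in\Hn$ put
$$
\iota(\xi)=\tfrac1{\sqrt2}\big(1+|z|^2-it,\ 2z,\ 1-|z|^2+it\big),\qquad E_\infty=\tfrac1{\sqrt2}(E_0-E_N).
$$
These vectors are null, and
$$
|\ip{\iota(\xi)}{\iota(\xi')}|=d(\xi,\xi')^2,\qquad\ip{\iota(\xi)}{E_\infty}=1,\qquad|\ip{\iota(\xi)}{E_1}|=\sqrt2\,|z_1|.
$$
The induced map $\Hn\to\Sp$ is the Cayley transform, and it pulls $\sigma$ back to a multiple of $|\iota(\xi)_0|^{-2N}d\xi$. We regard a solution $u$ of \eqref{main} as the function of weight $\alpha$ on the null cone with value $u(\xi)$ at $\iota(\xi)$. From now on we multiply the kernel in \eqref{main} by a suitable constant, which only rescales $u$, and we write the equation as $u=I(u^p)$. Then \eqref{main} is the case $\nu=E_\infty$ of the problem
\begin{equation}\label{sph}
u=Kf>0\quad\text{on }\Sp,\qquad f=u^p\,U_\nu^{\beta-p\alpha}\in L^1(\Sp).
\end{equation}
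The integrability of $f$ holds because $u$ is finite at some point. In \eqref{sph} we allow any vector $\nu\neq0$, \emph{provided that $\nu$ is null if $p<p^*$}. For $p=p^*$ the equation does not involve $\nu$, and the bubbles are exactly the solutions $U_o^\alpha$ with $\ip oo=1$.

If $g\in U(1,N)$, then $(u\circ g,g^{-1}\nu)$ also solves \eqref{sph}. Choosing $g$ with $g(0)=x$ will be called \emph{moving $x$ to the origin}.

\subsection*{Admissible functions}
A function $h$ on $\overline\B$ of weight $\tau>0$ is \emph{admissible} if it is smooth and positive in $\B$,
$$
D_vh\ge0\ \text{ for all }v\in\C^{1,N},\qquad\Box h\ge0\qquad\text{in }\B,
$$
and $h(r\,\cdot)\to h|_\Sp$ in $L^1(\Sp)$ as $r\uparrow1$. Such an $h$ is subharmonic, so its spherical means increase to $\int_\Sp h\,d\sigma$.

For a smooth positive $h$ of weight $\tau$ let $\phi=\tau^{-1}\log h$, and put
$$
\Gamma(\phi)=|\partial_{E_0}\phi|^2-\sum_{j\ge1}|\partial_{E_j}\phi|^2,\qquad T(\phi)=-\Box\phi.
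$$
Then
\begin{equation}\label{chain}
D_vh=\tau^2h\Big(|\partial_v\phi|^2+\frac1\tau D_v\phi\Big),\qquad\Box h=\tau^2h\Big(\Gamma(\phi)-\frac1\tau T(\phi)\Big).
\end{equation}
By homogeneity, at the point $X$ we have $\partial_X\phi=-1$, and $X$ lies in the kernel of the complex Hessian of $\phi$. Replacing $v$ by $v+(\partial_v\phi)X$ in \eqref{chain}, we see that $D_vh\ge0$ for all $v$ if and only if $\phi$ is plurisubharmonic. At $x=0$,
\begin{equation}\label{orig}
\Gamma(\phi)=1-\sum_{j\ge1}|\phi_j|^2,\qquad T(\phi)=\sum_{j\ge1}\phi_{j\bar j}.
\end{equation}
By invariance, an admissible $h$ therefore satisfies $\Gamma(\phi)\ge T(\phi)/\tau\ge0$, and $T(\phi)$ vanishes only where the whole complex Hessian of $\phi$ does. The inequality $\Gamma(\phi)\ge0$ says that $\log(\rho^\tau h)$ is $2\tau$-Lipschitz for the invariant distance with $\operatorname{dist}(0,x)=\operatorname{artanh}|x|$. In particular
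\begin{equation}\label{har}
(1+|x|)^{-2\tau}\le\frac{h(x)}{h(0)}\le(1-|x|)^{-2\tau},
\end{equation}
and the admissible functions of weight $\tau$ with $h(0)=1$ are precompact in $C_{\loc}(\B)$.

\begin{lemma}\label{alg}
Let $u$ be admissible of weight $\alpha$, and suppose that $f=u^pU_\nu^{\beta-p\alpha}$ is integrable on $\Sp$. Put
$$
\phi=\alpha^{-1}\log u,\qquad\theta=p/p^*,\qquad V=p^2f/u.
$$
Then $f$ is admissible of weight $\beta$, and
\begin{equation}\label{key}
D_\nu f\le V\,D_\nu u,\qquad\Box f\ge\theta^{-1}V\,\Box u+p\gamma f\,T(\phi).
\end{equation}
\end{lemma}

\begin{proof}
We have $\beta^{-1}\log f=\psi:=\theta\phi+(1-\theta)\log U_\nu$. The last term is present only when $\nu$ is null. In that case $\log U_\nu$ is pluriharmonic, $\partial_\nu\log U_\nu=0$ and $\Gamma(\log U_\nu)=0$. Hence $\psi$ is plurisubharmonic, $\partial_\nu\psi=\theta\partial_\nu\phi$ and $T(\psi)=\theta T(\phi)$. By \eqref{orig} and convexity, $\Gamma(\psi)\ge\theta\Gamma(\phi)$. Since $\theta\beta=p\alpha$, \eqref{chain} gives
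$$
D_\nu f=p^2\alpha^2f\Big(|\partial_\nu\phi|^2+\frac{D_\nu\phi}{p\alpha}\Big),\qquad\Box f\ge\theta\beta^2f\Big(\Gamma(\phi)-\frac{T(\phi)}\beta\Big).
$$
Comparing with \eqref{chain} for $u$ we obtain \eqref{key}.

Let $\mathcal H$ denote the Euclidean Poisson integral. Since $\log(u+\eps)$ is subharmonic and attains its boundary values in $L^1$, we get $\log u\le\mathcal H[\log u]$ by letting $\eps\to0$. For null $\nu$ we have $\log U_\nu=\mathcal H[\log U_\nu]$. So $f\le\mathcal H[f]$ by Jensen's inequality. The functions $f(r\,\cdot)$ are then uniformly integrable on $\Sp$. They converge to $f|_\Sp$ in measure, hence in $L^1$.
\end{proof}

For a function $f$ of weight $\beta$ on $\overline\B$ we define the function of weight $\alpha$
$$
\Phi f=Kf+\rho\,G(f/\rho)\ \text{ in }\B,\qquad\Phi f=Kf\ \text{ on }\Sp.
$$
The term $Kf$ depends only on $f|_\Sp$, and the other term only on $f|_\B$. The next identity is the basis of the paper.

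\begin{proposition}\label{inter}
We have $\Phi U_o^\beta=\ip oo^{-\gamma}U_o^\alpha$ whenever $\ip oo>0$. If $f$ is admissible of weight $\beta$, then
\begin{equation}\label{L1}
\int_\B\rho\,D_vf\,dx\le C|v|^2\int_\Sp f\,d\sigma,
\end{equation}
where $|v|$ is the Euclidean norm. Moreover $\Phi f$ is admissible, and
\begin{equation}\label{comm}
D_v\Phi f=G(D_vf),\qquad\Box\Phi f=G(\Box f).
\end{equation}
\end{proposition}

\begin{proof}
We first show that $\Phi1=1$. Let $\Psi=\rho\,G(1/\rho)$, a smooth positive radial function. The operator $\Delta_\B$ is the action of a multiple of the Casimir element, and $\tau(N-\tau)$ takes the same value at $\tau=\alpha$ and $\tau=\beta$. So by \eqref{cas} the equivariant operator $f\mapsto\rho\,G(f/\rho)$ commutes with $\rho\,\Box$ on $C^\infty(\overline\B)$. Applying this to $U_{E_0}^\beta$ we get
$$
\Box\Psi=\beta^2G1=\alpha^2=\Box U_{E_0}^\alpha.
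$$
Thus $1-\Psi$ is a multiple of $K1$, and $\Psi$ tends to a constant at $\Sp$. If this constant were positive, we would have $G(1/\rho)\ge c/\rho$ with $c>0$. Then $G^k(1/\rho)$ would be unbounded for all $k$, against (G2). So $\Psi\to0$ at $\Sp$, and $1-\Psi=K1$.

By equivariance, for $\ip oo>0$,
$$
\Phi U_o^\beta=\ip oo^{-\gamma}U_o^\alpha,\qquad GU_o^{\beta+1}=\frac{\alpha^2}{\beta^2}\ip oo^{-\gamma}U_o^{\alpha+1}.
$$
With \eqref{DU}, this proves \eqref{comm} for $f=|1-x\cdot\bar y|^{-2\beta}$, $y\in\B$. Derivatives in $y,\bar y$ at $y=0$ produce all monomials in $x,\bar x$, so these functions span a dense subspace of $C^2(\overline\B)$. Hence \eqref{comm} holds in the sense of distributions for all $f\in C^2(\overline\B)$.

Now let $f$ be admissible and $f_r(x)=f(rx)$. Green's formula for $f_r$ and Fatou's lemma give $\int_\B\rho\sum_{j\ge1}f_{j\bar j}\le C\int_\Sp f$. At $X=(1,x)$ we have
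$$
D_{E_0}f\le2D_Xf+2D_{(0,x)}f\le2\beta^2f+2\sum_{j\ge1}f_{j\bar j}.
$$
As the complex Hessian of $f$ is nonnegative, \eqref{L1} follows, and all entries of the Hessian lie in $L^1(\rho\,dx)$. Since $D_vf_r(x)=(D_{v_r}f)(rx)$ with $v_r=(v_0,rv_1,\dots,rv_N)$, we have $D_vf_r\to D_vf$ in $L^1(\rho\,dx)$. Also $f_r\to f$ in $L^1(\B)$ and in $L^1(\Sp)$. By (G1), \eqref{comm} passes to the limit.

The function $\Phi f$ is smooth by (G3), and \eqref{comm} gives the required signs. It remains to check the boundary values. We have $Kf(r\,\cdot)\to Kf$ in $L^1(\Sp)$ by dominated convergence. The spherical means of $\rho\,G(f/\rho)$ are at most $\Psi\int_\Sp f$, so they tend to zero.
\end{proof}

\begin{lemma}\label{ext}
Every solution $u$ of \eqref{sph} has an admissible extension to $\overline\B$ such that $f=u^pU_\nu^{\beta-p\alpha}$ is admissible and $u=\Phi f$. The construction commutes with $U(1,N)$, and
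\begin{equation}\label{univ}
f(0)\le\int_\Sp f\,d\sigma\le Cu(0),\qquad\rho^\gamma V\le C\quad\text{in }\B,
\end{equation}
with $C=C(n,\gamma)$.
\end{lemma}

\begin{proof}
Let $u_0=Kf$, which is admissible by \eqref{DU}, and define
$$
f_j=u_j^pU_\nu^{\beta-p\alpha},\qquad u_{j+1}=\Phi f_j.
$$
By \eqref{sph}, $u_j=u$ and $f_j=f$ on $\Sp$ for all $j$. By Lemma \ref{alg} and Proposition \ref{inter}, all these functions are admissible. Since $u_1\ge u_0$, the sequence increases, and $u_j\le\mathcal H[u]$ by subharmonicity. Its limit $u$ is locally Lipschitz and satisfies $u=\Phi f$ by monotone convergence. Repeated use of (G3) shows that $u$ is smooth in $\B$. The sign conditions pass to the limit, and $u_0\le u\le\mathcal H[u]$ gives the boundary values. So $u$ is admissible, and $f$ is admissible by Lemma \ref{alg}.

Each step is equivariant. The first part of \eqref{univ} follows from $u(0)\ge Kf(0)$. The function $\rho^\gamma V$ has weight zero, so the second part follows by moving a point to the origin.
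\end{proof}

We also record an elementary fact. Let $h$ be smooth and positive in $\B$, of weight $\tau$, and let $\phi=\tau^{-1}\log h$. For $o\ne0$,
\begin{equation}\label{rank}
\partial_v\phi\equiv0\ \text{ for all }v\in o^\perp\quad\Longrightarrow\quad\ip oo\ge0\ \text{ and }\ h=c\,U_o^\tau.
\end{equation}
Indeed, $\partial_X\phi=-1$ forces $\ip Xo\ne0$ and $\partial_v\phi=-\ip vo/\ip Xo$ for all $v$ and all $X$ in the open cone.

\section{Proof of Theorem \ref{teo1}}\label{s1}

Theorems \ref{teo1} and \ref{teo2} both come from the following alternative.

\begin{proposition}\label{alt}
Let $\ip\nu\nu\in\{0,-1\}$, and let $u$ be a solution of \eqref{sph} with $u\le MU_\nu^\alpha$ on $\Sp$ for some $M$. Then $p=p^*$, and one of the following holds:
\begin{itemize}
\item[(i)] $u$ is a bubble;
\item[(ii)] $\ip\nu\nu=-1$ and the extension of $u$ satisfies $\partial_\nu u\equiv0$.
\end{itemize}
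\end{proposition}

\begin{proof}
We extend $u$ by Lemma \ref{ext} and put
$$
a=\Box u\ge0,\qquad b=D_\nu u\ge0.
$$
By \eqref{comm} and \eqref{key},
\begin{equation}\label{ab}
a=G(\Box f)\ge\theta^{-1}G(Va),\qquad b=G(D_\nu f)\le G(Vb).
\end{equation}
The function $uU_\nu^{-\alpha}$ has a plurisubharmonic logarithm, so it is subharmonic. Hence
\begin{equation}\label{M}
u\le MU_\nu^\alpha,\qquad V\le p^2M^{p-1}U_\nu^\gamma\qquad\text{in }\B.
\end{equation}
Moving a point to the origin does not change $M$. The functions $\rho a/u$, $\rho b/u$, $\rho^\gamma V$ and $\rho U_\nu$ have weight zero, so we may estimate them after acting by any element of $U(1,N)$.

\medskip
\noindent\emph{Step 1: $\rho b\le Cu$ in $\B$.}
Fix $x\in\B$. We claim that, after acting by $U(1,N)$,
\begin{equation}\label{frame}
|\nu|\le2,\qquad V\le C\ \text{ in }\{y\in\B:|y-x|<1/4\},
\end{equation}
with $C$ independent of $x$. If $\rho U_\nu\ge1$ at $x$, we move $x$ to the origin. Then $|\nu_0|\le1$, and \eqref{frame} follows from \eqref{univ}. Otherwise let $k=(1-\ip\nu\nu)^{1/2}\in\{1,\sqrt2\}$, and choose $s\in(0,1)$ with
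$$
\frac{1-s^2}{(1+ks)^2}=(\rho U_\nu)(x).
$$
By Witt's theorem we may assume that $\nu=(1,-k,0,\dots,0)$ and $x=(s,0,\dots,0)$. Then $U_\nu(y)=|1+ky_1|^{-2}\le4$ for $|y-x|<1/4$, and \eqref{frame} follows from \eqref{M}.

By \eqref{L1}, \eqref{univ} and (G1), the norms of $D_\nu f$ and $b$ in $L^1(\rho\,dx)$ are at most $Cu(0)$. Let $O_i=\{y\in\B:|y-x|<2^{-i-2}\}$. We have $D_\nu f\le Cb$ in $O_0$, and the kernel of $G$ is bounded away from the diagonal. Therefore
$$
b\le C\,G(b\mathbf 1_{O_{i}})+C_iu(0)\quad\text{in }O_{i+1}.
$$
Iterating a fixed number of times and using (G2), we get $b(x)\le Cu(0)$. Finally $u(0)\le Cu(x)$ by \eqref{har}, and $\rho\le1$.

\medskip
\noindent\emph{Step 2: for every $\eps>0$ there is $c>0$ such that $\rho a\ge cu$ in $\Omega_\eps:=\{\rho^\gamma V\ge\eps\}$.}
If not, we move the offending points to the origin and obtain solutions $u_j$ with $V_j(0)\ge\eps$ and $a_j(0)/u_j(0)\to0$. A subsequence of $f_j/f_j(0)$ converges locally uniformly to a function $h$ of weight $\beta$ with $h(0)=1$. By \eqref{univ}, the spherical means of $h$ are at most $C/\eps$. By (G1),
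$$
\frac1{f_j(0)}\int_\B\rho\,\Box f_j\,dx\le\frac{Ca_j(0)}{f_j(0)}\to0,
$$
so $\Box h=0$. The spherical mean of $h$ is then the function \eqref{rad} with $\tau=\beta$, which is unbounded. This is a contradiction. Since $V>0$, it follows in particular that $a>0$ in $\B$.

\medskip
\noindent\emph{Step 3: a maximum principle.}
We claim that, for $\eps$ small enough,
\begin{equation}\label{small}
G\big(\mathbf 1_{\B\setminus\Omega_\eps}Vu/\rho\big)\le\frac{u}{2\rho}\quad\text{in }\B.
\end{equation}
It suffices to prove this at the origin, with $\eps$ independent of the solution. Recall that $Vu=p^2f$, and let $\frac12<r<1$. In the region $|y|>r$ the kernel is bounded, so this region contributes at most
$$
C\int_{|y|>r}f\,dy\le C(1-r)u(0).
$$
By \eqref{har}, the region $|y|\le r$ contributes at most $C_r\eps\,u(0)$. Choosing first $r$ and then $\eps$, we obtain \eqref{small}.

Fix this $\eps$ and let $\kappa=\sup_{\Omega_\eps}b/a$, with $\kappa=0$ if $\Omega_\eps$ is empty. By Steps 1 and 2, $\kappa<\infty$. The function $W=(b-\kappa a)_+$ vanishes in $\Omega_\eps$, and $W\le G(VW)$ by \eqref{ab}. By Step 1, $m=\sup_\B\rho W/u$ is finite, and \eqref{small} gives $m\le m/2$. Therefore
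\begin{equation}\label{kap}
b\le\kappa a\quad\text{in }\B.
\end{equation}

Suppose that $\kappa=0$. Then $\partial_\nu u\equiv0$ by \eqref{chain}. At the origin this reads $\nu_0=\sum_{j\ge1}\nu_j\phi_j$. Since $a>0$, we have $\sum_{j\ge1}|\phi_j|^2<1$ there, so $\nu$ is not null. Hence $p=p^*$ and (ii) holds.

From now on let $\kappa>0$. By \eqref{ab} and \eqref{kap}, $b\le\kappa G(Va)\le\theta\kappa a$. So $\theta=1$, that is, $p=p^*$ and $f=u^p$. We prove that (i) holds.

\medskip
\noindent\emph{Step 4: a limit of transforms of $u$ is a bubble.}
By \eqref{key} and \eqref{kap},
\begin{equation}\label{def}
\kappa a-b=G(\kappa\Box f-D_\nu f),\qquad\kappa\Box f-D_\nu f\ge\kappa p\gamma f\,T(\phi)\ge0.
\end{equation}
Take a sequence of points of $\Omega_\eps$ along which $b/a\to\kappa$, and move them to the origin. We obtain pairs $(u_j,\nu^j)$ with $\eps\le p^2u_j(0)^{p-1}\le C$. By \eqref{M} the numbers $|\nu^j_0|$ are bounded, and so are the vectors $\nu^j$. Along a subsequence, $\nu^j\to\nu^*$ and $u_j\to u_*>0$ locally uniformly in $\B$. Put $f_*=u_*^p$ and $\phi_*=\alpha^{-1}\log u_*$. The spherical means of the $f_j$ are uniformly bounded. So those of $f_*$ are bounded, and $f_j\to f_*$ in $L^1(\B)$.

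Since $a_j(0)\le\alpha^2u_j(0)$, we have $(\kappa a_j-b_j)(0)\to0$. By \eqref{def} and (G1),
\begin{equation}\label{lim}
\kappa\Box f_*=D_{\nu^*}f_*,\qquad T(\phi_*)=0
\end{equation}
in the sense of distributions. The second equation is elliptic, so $\phi_*$ is smooth. Being plurisubharmonic, it is pluriharmonic.

Let $\chi\in C_c^\infty(\B)$ with $0\le\chi\le1$. By \eqref{comm} and (G1), $D_vu_j\ge c\int_\B\chi\rho\,D_vf_j$ everywhere in $\B$. Passing to the limit and using \eqref{chain}, we get
$$
\alpha^2u_*|\partial_v\phi_*|^2\ge c\beta^2\int_\B\chi\rho f_*|\partial_v\phi_*|^2\,dx\quad\text{in }\B.
$$
At the origin the left side vanishes for all $v$ in a hyperplane $o^\perp$. So $\partial_v\phi_*\equiv0$ for these $v$. By \eqref{rank}, after rescaling $o$, we have $u_*=U_o^\alpha$ with $\ip oo\ge0$. The vector $o$ is not null, because $f_*=U_o^\beta$ has bounded spherical means.

The functions $u_j-\rho\,G(f_j/\rho)=Kf_j$ are annihilated by $\Box$, and so is their limit. Hence
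$$
\Box u_*=\Box\Phi f_*=\ip oo^{-\gamma}\,\Box u_*,
$$
which gives $\ip oo=1$. By \eqref{lim} and \eqref{DU}, $|\ip{\nu^*}o|^2=\kappa>0$.

\medskip
\noindent\emph{Step 5: conclusion.}
Acting by one more fixed element of $U(1,N)$, we may assume that $o=E_0$. Then $u_*=1$ and $\nu^*_0\ne0$. Hence
$$
\Sigma=\{\zeta\in\Sp:\ip{(1,\zeta)}{\nu^*}=0\}
$$
is a compact null set contained in an open hemisphere. We have
$$
Kf_j(0)=u_j(0)-G(f_j/\rho)(0)\to1-G(1/\rho)(0)=K1(0).
$$
As $K$ is symmetric on $\Sp$ and $K1=1$ there, this gives $\int_\Sp u_j=\int_\Sp u_j^p\to1$. So the integral of the nonnegative function $u_j^p-1-p(u_j-1)$ tends to zero, and $u_j\to1$ in measure on $\Sp$.

By \eqref{M}, on each compact subset of $\Sp\setminus\Sigma$ the $u_j$ are uniformly bounded for large $j$. The equation $u_j=K(u_j^p)$ then makes them equicontinuous there. Thus $u_j\to1$ locally uniformly in $\Sp\setminus\Sigma$. By Lemma \ref{iso}, $u_j$ is a bubble for large $j$, and therefore $u$ is a bubble.
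\end{proof}

Taking $\nu=E_\infty$ we obtain Theorem \ref{teo1} for solutions which are bounded in $\Hn$. We now remove this restriction.

\begin{proposition}\label{bound}
There is $C=C(n,\gamma,p)$ with the following property. Let $u$ be a solution of \eqref{main} which is locally bounded outside a closed set $\Lambda$. If $p=p^*$, assume that $u$ is not a bubble. Then $\Lambda\ne\emptyset$ and
$$
u(\xi)\le C\,d(\xi,\Lambda)^{-\frac{2\gamma}{p-1}}.
$$
\end{proposition}

\begin{proof}
Any solution satisfies $u\ge cR^{-4\alpha}\int_{B_R(\xi)}u^p$ in $B_R(\xi)$. Raising this to the power $p$ and integrating, and then summing over dyadic annuli, we get
\begin{equation}\label{mor}
\int_{B_R(\xi)}u^p\le CR^{4\alpha-\frac{2\gamma}{p-1}},\qquad\int_{\Hn\setminus B_R(\xi)}\frac{u^p}{d(\xi,\cdot)^{4\alpha}}\le CR^{-\frac{2\gamma}{p-1}}.
\end{equation}

Suppose that the statement fails. Then there are $u_j,\Lambda_j$ as above such that the supremum of $u_j^{(p-1)/(2\gamma)}d(\cdot,\Lambda_j)$ outside $\Lambda_j$ exceeds $2j$, where $d(\cdot,\emptyset)=\infty$. The doubling lemma \cite[Lemma 5.1]{PQS} gives points $\xi_j\notin\Lambda_j$ such that, with $r_j=u_j(\xi_j)^{-(p-1)/(2\gamma)}$, the solutions
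$$
v_j(\xi)=r_j^{\frac{2\gamma}{p-1}}u_j(\xi_j\circ\delta_{r_j}\xi)
$$
satisfy $v_j(0)=1$ and $v_j\le2^{2\gamma/(p-1)}$ in $B_j$. By the equation and \eqref{mor}, a subsequence converges locally uniformly to a bounded solution $v$. By Proposition \ref{alt}, $p=p^*$ and $v$ is a bubble.

After acting by a fixed element of $U(1,N)$, we have $v_j\to1$ locally uniformly on $\Sp$ minus a point. By Lemma \ref{iso}, $v_j$ is a bubble for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1} and Corollary \ref{cor}]
By Lemma \ref{reg}, the solution in Theorem \ref{teo1} is locally bounded. So the theorem follows from Proposition \ref{bound} with $\Lambda=\emptyset$. The corollary follows from the theorem and Lemma \ref{repr}.
\end{proof}

\section{Proof of Theorem \ref{teo2}}\label{s2}

In this section $p=p^*$, so that $\frac{2\gamma}{p-1}=2\alpha$. The upper bound is Proposition \ref{bound}.

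Assume that $\Lambda\subset\{z_1=0\}$. Then $d(\xi,\Lambda)\ge|z_1|$, so $u\le C|z_1|^{-2\alpha}$. On the sphere this reads $u\le MU_{E_1}^\alpha$. Since $u$ is not a bubble, Proposition \ref{alt} with $\nu=E_1$ gives $\partial u/\partial X_1\equiv0$ in the open cone. The function $u$ is real, and the slices of the cone in the direction $E_1$ are discs centred at $X_1=0$. So the extension is invariant under $X_1\mapsto e^{i\vartheta}X_1$. The same holds for its boundary values, almost everywhere and then, by \eqref{main}, everywhere. Through $\iota$, this is the invariance under $z_1\mapsto e^{i\vartheta}z_1$.

If $\Lambda\subset\{z=0\}$, this applies in every unitary system of coordinates of $\C^n$. By the spectral theorem, the resulting rotations generate $U(n)$. Hence $u$ depends only on $|z|$ and $t$.\qed

\section{Proof of Theorem \ref{teo3}}\label{s3}

In this section $\gamma=1$ and $p=1+\frac2n$. Let $L$ be the positive multiple of $-\Delta_{\Hn}$ whose inverse is $I$. After multiplying $u$ by a constant we have $Lu=u^p$. By Lemma \ref{repr}, $u\in L^p_{\loc}(B_2)$ and the equation holds in $B_2$ in the sense of distributions.

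\medskip
\noindent\emph{Step 1: the upper bound.}
For small $r$, the function $H=u-I(u^p\mathbf 1_{B_r})$ is positive on $\partial B_1$. Since $LH\ge0$, the maximum principle gives $H\ge c>0$ in $B_1$. Let $\chi\in C_c^\infty(B_r)$, with $0\le\chi\le1$ and $\chi=1$ near $0$. Put $\tilde u=\chi u$ and $h=L\tilde u-\tilde u^p$. Then $h$ is continuous, with compact support away from $0$, and
\begin{equation}\label{loc}
\tilde u=I(\tilde u^p+h),\qquad Ih\ge H\ge c\ \text{ near }0.
\end{equation}
The first bound in \eqref{mor} holds for $\tilde u$ and centres near $0$. For small balls the same proof applies, as $\tilde u\ge I(\tilde u^p)$ near $0$, and for the other balls we use $\tilde u^p\in L^1$. The second bound follows from the first.

Suppose that $|\xi|^n\tilde u$ is unbounded. As in Proposition \ref{bound}, there are $\xi_j\to0$ and $r_j\to0$ such that $v_j=r_j^n\tilde u(\xi_j\circ\delta_{r_j}\cdot)$ converges locally uniformly to a bubble. Here
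$$
v_j=I(v_j^p+h_j),\qquad h_j=r_j^{n+2}h(\xi_j\circ\delta_{r_j}\cdot),
$$
and $Ih_j\to0$ uniformly. We view $h_j$ as a function of weight $\beta$ on $\Sp$. Its support shrinks to the point at infinity, and a change of variables gives
$$
\int_\Sp|h_j|\,d\sigma\le Cr_j^n,\qquad\int_\Sp h_j\,d\sigma=r_j^n\big(c_n\,Ih(0)+o(1)\big),\quad c_n>0.
$$
By \eqref{loc}, $0<\|h_j\|_{L^1}\le C\int_\Sp h_j$ for large $j$. Because the supports shrink to a point, this persists after acting by the fixed element of $U(1,N)$ which takes the limit bubble to $1$. Lemma \ref{iso} then gives $h_j=0$, a contradiction. Hence $u\le C|\xi|^{-n}$ in $B_1$.

\medskip
\noindent\emph{Step 2: the lower bound.}
Fix $\xi_0$ with $|\xi_0|=1$ and put
$$
w(r)=r^nu(\delta_r\xi_0),\qquad v_r=\frac{u(\delta_r\,\cdot)}{u(\delta_r\xi_0)},\qquad\text{so that}\quad Lv_r=w(r)^{p-1}v_r^p.
$$
By Step 1, $u^{p-1}\le C|\xi|^{-2}$. The Harnack inequality for $L$ with a bounded potential \cite{CGL} shows that $r^nu$ is comparable to $w(r)$ on $\partial B_r$. Together with subelliptic estimates, it also shows that $v_r$ is precompact in $C^\infty_{\loc}(\Hn\setminus\{0\})$ as $r\to0$. If $\liminf_{r\to0}w>0$, the lower bound follows. We assume that $\liminf_{r\to0}w=0$ and show that the singularity is removable.

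Let $\mathcal E$ be the generator of the dilations. Let $\nabla$ be the horizontal gradient, normalized so that $L=\nabla^*\nabla$. For $\chi\in C_c^\infty(B_2)$ equal to $1$ near $0$, consider the Pohozaev integral (cf.\ \cite{GL})
$$
\mathcal P(u)=\int(\mathcal Eu+nu)\nabla u\cdot\nabla\chi-\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)\mathcal E\chi.
$$
It does not depend on $\chi$. To see this, test the equation with $(\chi_1-\chi_2)(\mathcal Eu+nu)$ and use $[\nabla,\mathcal E]=\nabla$ and $\operatorname{div}\mathcal E=Q$. By scaling, $\mathcal P(u)=\mathcal P(w(r)v_r)$.

Let $r_j\to0$ with $w(r_j)\to0$. A subsequence of $v_{r_j}$ converges to a positive $L$-harmonic function in $\Hn\setminus\{0\}$. By the theorems of B\^ocher and Liouville for $L$ (see \cite{BLU}), the limit is $A|\xi|^{-2n}+B$ with $A,B\ge0$ and $A+B=1$. On this function, the quadratic part of $\mathcal P$ equals
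$$
nAB\int\nabla|\xi|^{-2n}\cdot\nabla\chi=cAB,\qquad c>0;
$$
the coefficient of $A^2$ vanishes by scale invariance. So $\mathcal P(u)=w(r_j)^2(cAB+o(1))$. This gives first $\mathcal P(u)=0$ and then $AB=0$. Consequently
\begin{equation}\label{slope}
\frac{|r_jw'(r_j)|}{w(r_j)}\to|n-2nA|=n\quad\text{whenever }r_j\to0\text{ and }w(r_j)\to0.
\end{equation}

Thus there are $r_0,\eps_0>0$ such that $w'(r)\ne0$ if $r<r_0$ and $w(r)<\eps_0$. Choose $s_2<s_1<r_0$ with $w(s_2)<w(s_1)<\eps_0$. If $w(s)\ge\eps_0$ for some $s<s_2$, then $w$ has an interior minimum below $\eps_0$ in $[s,s_1]$, which is impossible. So $w<\eps_0$ and $w'\neq0$ in $(0,s_2)$. It follows that $w$ is increasing there and that $w(r)\to0$ as $r\to0$.

By \eqref{slope}, $rw'/w\to n$. Hence $u=O(|\xi|^{-\eps})$ for every $\eps>0$. By \eqref{loc}, $u$ is bounded near $0$, and by subelliptic regularity it is smooth.

\medskip
\noindent\emph{Step 3: asymptotic symmetry.}
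This is clear if the singularity is removable. Otherwise, for any $r_j\to0$, a subsequence of $r_j^nu(\delta_{r_j}\cdot)$ converges locally uniformly to a positive solution in $\Hn\setminus\{0\}$. By the lower bound, this solution is unbounded. By Lemma \ref{repr} and Theorem \ref{teo2}, it is $U(n)$-invariant. Hence $u(Az,t)/u(z,t)\to1$ as $(z,t)\to0$, uniformly in $A\in U(n)$.\qed

\section{Proof of Theorem \ref{teo4}}\label{s4}

This is the limit case $\alpha=0$, $\beta=N$ of the construction. Write $\hat\eta=(1,\eta)$ and, with $c$ as in \eqref{liou}, define
$$
\phi(X)=-\int_\Sp\log|\ip X{\hat\eta}|^2\,e^{F(\eta)}d\sigma(\eta)+\frac cN,\qquad f=e^{N\phi}.
$$
Then $\phi$ is pluriharmonic in the open cone. The function $f$ has weight $N$, is continuous and positive on $\overline\B$, and equals $e^F$ on $\Sp$. We have
$$
\partial_v\phi(X)=-\ip vY,\qquad Y=\int_\Sp\frac{\hat\eta}{\ip{\hat\eta}X}\,f(\eta)\,d\sigma(\eta).
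$$
The vector $Y$ is the barycentre of a non-atomic probability measure on the boundary of the strictly convex set $\{Y':\ip{Y'}X=1,\ \ip{Y'}{Y'}\ge0\}$. So $\Gamma(\phi)=\ip YY>0$, and $f$ is admissible. The proof of \eqref{L1} applies to it.

Let $G_0$ be defined like $G$, with $\alpha=0$ and with the normalization $G_01=1$. It satisfies (G1)--(G3), and $G_0U_o^{N+1}=U_o$ when $\ip oo=1$. At each $X=(1,x)$, $x\in\B$, consider the nonnegative Hermitian form
$$
H_X(v,v')=N^{-2}G_0\big(\partial_v\overline{\partial_{v'}}f\big)(x)=G_0\big(f\,\partial_v\phi\,\overline{\partial_{v'}\phi}\big)(x).
$$
We claim that
\begin{equation}\label{HX}
H_X(v,X)=\int_\Sp\frac{\ip v{\hat\eta}}{\ip X{\hat\eta}}\,f(\eta)\,d\sigma(\eta).
\end{equation}
With the first expression for $H_X$, both sides are linear in $f$. By the density and dilation argument of Proposition \ref{inter}, it suffices to check \eqref{HX} for $U_o^N$ with $\ip oo=1$. The left side is then $\ip vo/\ip Xo$. So is the right side, because $U_o^N|_\Sp$ is the Poisson--Szeg\H o kernel, which reproduces antiholomorphic functions.

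Thus $H_X(v,X)=-\partial_v\phi$ and $H_X(X,X)=1$. By the Cauchy--Schwarz inequality, the form
$$
\omega_X(v,v')=H_X(v,v')-\partial_v\phi\,\overline{\partial_{v'}\phi}
$$
is nonnegative, and $X$ lies in its kernel. So its trace with respect to $\ip\cdot\cdot$ equals $-T_0$, where $T_0\ge0$ vanishes only where $\omega_X$ does. Put $a=\Gamma(\phi)$ and $b=|\partial_{E_0}\phi|^2$. Then $0<a\le b$ and
$$
a=G_0(fa)+T_0,\qquad b\le G_0(fb).
$$
By \eqref{L1}, $b\in L^1(\rho\,dx)$. Since $f$ is bounded, (G2) shows that $b$ is bounded. By the symmetry of $G_0$,
$$
\int_\B fb\,T_0\,\rho\,dx=\int_\B fa\,\big(b-G_0(fb)\big)\rho\,dx\le0.
$$
Hence $T_0\equiv0$ and $\omega\equiv0$, that is, $|\partial_v\phi|^2=G_0(f|\partial_v\phi|^2)$ for all $v$.

In particular, if $\partial_v\phi$ vanishes at the origin, then it vanishes identically. By \eqref{rank}, $f=U_o^N$ with $\ip oo\ge0$. Since $f$ is bounded and $\int_\Sp f=1$, we have $\ip oo=1$. This is the stated formula.\qed

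\appendix

\section{Isolation of the bubbles}\label{appA}

The next lemma extends the isolation theorem of J.~Li \cite{JLi} to all orders, to larger exceptional sets and to equations with a source. The use of the convex remainder $R_j$ and of its barycentre is his.

\begin{lemma}\label{iso}
Let $p=p^*$, and let $\Sigma\subset\Sp$ be a compact null set contained in an open hemisphere. Let $0\le u_j\in L^p(\Sp)$ and $h_j\in L^1(\Sp)$ satisfy
$$
u_j=K(u_j^p+h_j)\ \text{ on }\Sp,\qquad u_j\to1\ \text{ locally uniformly in }\Sp\setminus\Sigma.
$$
Assume either that $h_j=0$, or that the supports of $h_j$ shrink to a point of $\Sigma$ and $\|h_j\|_{L^1}\le C\int_\Sp h_j$. Then, for large $j$, $h_j=0$ and $u_j$ is a bubble.
\end{lemma}

\begin{proof}
Put $\varphi_j=u_j-1$ and $R_j=u_j^p-1-p\varphi_j\ge0$. Then
\begin{equation}\label{lin}
(1-pK)\varphi_j=K(R_j+h_j).
\end{equation}
Integrating, $(1-p)\int\varphi_j=\int R_j+\int h_j$. The negative part of $\varphi_j$ tends to zero in $L^1$ by dominated convergence. Therefore $\varphi_j$, $R_j$ and $h_j$ all tend to zero in $L^1$.

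It follows that $J_j=\rho^\alpha K(u_j^p+h_j)$ converges to $J=\rho^\alpha K1$ locally uniformly in $\B$. We claim that $J$ has a strict maximum at $0$. For $g\in U(1,N)$ we have $J(g(0))=J(0)\int_\Sp U^p$, where $U$ is the bubble $U_{E_0}^\alpha\circ g$. Since $\int U^p=\int U$, Jensen's inequality gives $\int U^p\le1$. Equality holds only if $U\equiv1$, that is, $g(0)=0$.

So $J_j$ has critical points tending to $0$. We move them to the origin by elements tending to the identity, which preserves the hypotheses. The condition $\nabla J_j(0)=0$ means that $\int(u_j^p+h_j)\eta\,d\sigma=0$.

On spherical harmonics of bidegree $(k,l)$, the operator $K$ acts by the factor
$$
\frac{(\alpha)_k(\alpha)_l}{(\beta)_k(\beta)_l},\qquad(\alpha)_k=\alpha(\alpha+1)\cdots(\alpha+k-1),
$$
see \cite[(0.5)]{BFM} or \cite{FL}. This factor equals $1/p$ exactly when $k+l=1$. Hence
\begin{equation}\label{bar}
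\int_\Sp\varphi_j\,\eta\,d\sigma=0,\qquad\int_\Sp(R_j+h_j)\,\eta\,d\sigma=0.
\end{equation}
The operator $K$ is compact on $L^1(\Sp)$, and the kernel of $1-pK$ consists of the linear functions. By Fredholm theory, \eqref{lin} and the first identity in \eqref{bar} give
$$
\|\varphi_j\|_{L^1}\le C\big(\|R_j\|_{L^1}+\|h_j\|_{L^1}\big).
$$

Choose a real linear function $\ell$ and an open neighbourhood $O$ of $\Sigma$ with $\ell\ge1$ in $O$. By the assumption on $h_j$, we have $\int h_j\ell\ge c\|h_j\|_{L^1}$ for large $j$. The second identity in \eqref{bar} then gives
$$
\int_OR_j+c\|h_j\|_{L^1}\le C\int_{\Sp\setminus O}R_j.
$$
On $\Sp\setminus O$ we have $\varphi_j\to0$ uniformly, so $R_j\le o(1)|\varphi_j|$ there. Altogether $\|\varphi_j\|_{L^1}\le o(1)\|\varphi_j\|_{L^1}$. Hence $\varphi_j=0$, and then $h_j=0$, for large $j$.
\end{proof}

\section{Regularity and integral representation}\label{appB}

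The following two lemmas are standard, and we include the proofs for completeness. For the Euclidean version of the first, see \cite{YLi}.

\begin{lemma}\label{reg}
Let $q=\frac{2Q}{Q-2\gamma}$. Every solution $u\in L^q_{\loc}(\Hn)$ of \eqref{main} is locally bounded.
\end{lemma}

\begin{proof}
Let $\xi$ range over a compact set, and put $m(r)=\|u\|_{L^q(B_r(\xi))}$. Write $u=I(u^p\mathbf 1_{B_r(\xi)})+h$. Comparing kernels, we have $\sup h\le C\inf h\le C\inf u$ over $B_{r/2}(\xi)$. The operator $I$ is bounded from $L^{q'}$ to $L^q$ \cite{FS}. Using also H\"older's inequality, we get for $0<s<\frac12$
$$
m(sr)\le C\Big(\|u^{p-1}\|_{L^{Q/(2\gamma)}(B_r(\xi))}+s^{Q/q}\Big)m(r).
$$
Since $(p-1)Q/(2\gamma)\le q$, the norm in the bracket tends to zero with $r$, uniformly in $\xi$. By iteration, $m(r)\le C_\eps r^{Q/q-\eps}$ for every $\eps>0$ and $r\le1$. So $\int_{B_r(\xi)}u^p\le C_\eps r^{Q-p\eps}$. Taking $p\eps<2\gamma$ and summing over dyadic annuli, we find that $I(u^p)$ is locally bounded.
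\end{proof}

\begin{lemma}\label{repr}
Let $\gamma=m\in\{1,\dots,n\}$, and let $u$ be a positive smooth solution of $\mathcal L_mu=u^p$ in an open set $\Omega$.
\begin{itemize}
\item[(i)] If $p=p^*$ and $\Omega$ is a punctured neighbourhood of $0$, then $u^p$ is integrable near $0$ and the equation holds across $0$ in the sense of distributions.
\item[(ii)] If $\Omega=\Hn$, or if $p=p^*$ and $\Omega=\Hn\setminus\{0\}$, then a constant multiple of $u$ agrees in $\Omega$ with a solution of \eqref{main}.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $\mathcal L_m$ is real, formally self-adjoint, left invariant and homogeneous of degree $2m$. Let $\chi$ be a cut-off function, let $k$ be large and $p'=p/(p-1)$. Testing the equation with $\chi^k$ and using H\"older's inequality, we get
\begin{equation}\label{test}
\int u^p\chi^k\le\int|\mathcal L_m(\chi^k)|^{p'}\chi^{-kp'/p}.
\end{equation}
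A standard transition of $\chi$ in $B_{2r}\setminus B_r$ contributes $Cr^{Q-2mp'}$ to the right side.

(i) Here $Q-2mp'=\frac{Q-2m}2>0$. We cut off at scale $r$ around $0$ and let $r\to0$. Then \eqref{test} shows that $u^p$ is integrable near $0$. The error caused by this cut-off in the weak formulation is at most $Cr^{-2m}\int_{B_{2r}}u\le Cr^{Q/p'-2m}$, which tends to zero.

(ii) By (i), the equation holds weakly in $\Hn$ in both cases. So \eqref{test} gives $\int_{B_R}u^p\le CR^{Q-2mp'}$, and hence $R^{-Q}\int_{B_{2R}}u\to0$ as $R\to\infty$. Let $0\le\varphi\in C_c^\infty(\Hn)$, so that $\mathcal L_mI\varphi=c\varphi$ with $c>0$. Test the equation with $\chi_RI\varphi$, where $\chi_R$ is a standard cut-off between $B_R$ and $B_{2R}$. This gives
$$
\int u^p\chi_R\,I\varphi=c\int u\varphi+O\Big(R^{-Q}\int_{B_{2R}}u\Big).
$$
Letting $R\to\infty$, we obtain $I(u^p)=cu$ almost everywhere. Both sides are continuous in $\Omega$, so they agree there.
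\end{proof}

\end{document}
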